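\documentclass[11pt]{amsart}
\usepackage{amssymb, latexsym, mathrsfs}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Vc}{\overline{V^+}}

\begin{document}

\title[Lorentzian Kac-Moody algebras and congruence subgroups]
{Lorentzian Kac-Moody algebras, congruence subgroups and automorphic correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Lorentzian Kac-Moody algebra of rank $n\ge 3$ has an automorphic correction of integral weight if and only if its even Weyl group, extended by the symmetries of the simple roots, is a congruence subgroup. The correction is then a finite sum of theta series attached to a Clifford algebra. We deduce that every symmetrizable hyperbolic Kac-Moody algebra, of any rank, has a holomorphic automorphic correction, which can be chosen to preserve all root multiplicities up to a given height. On the other hand, exactly one of the sixteen symmetric elliptic algebras of rank $3$ with a lattice Weyl vector has no automorphic correction at all. This disproves a conjecture of Gritsenko and Nikulin. We also show that a holomorphic correction of an elliptic algebra always has infinitely many odd simple roots.
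\end{abstract}

\maketitle

\section*{Introduction}

The denominator function of an affine Kac-Moody algebra is a Jacobi form. Beyond the affine case this automorphy is lost, but Borcherds \cite{Bor} found that it can sometimes be restored by adjoining imaginary simple roots. Gritsenko and Nikulin \cite{GN-97, GN-I, GN-02} made this a general notion. An {\em automorphic correction} of a Lorentzian Kac-Moody algebra $\mathfrak g$ of rank $n$ is a generalized Kac-Moody superalgebra, with the same real simple roots, whose denominator function is a modular form on $O(n,2)$. (See Section \ref{correction}.) The basic question is which algebras $\mathfrak g$ have one.

Nikulin \cite{N} showed that $\mathfrak g$ needs a lattice Weyl vector, and that its Weyl group $W$, extended by the group $\Sym$ of symmetries of the simple roots, must be arithmetic. In the introduction of \cite{GN-97}, Gritsenko and Nikulin conjectured that every algebra with a lattice Weyl vector and a Weyl chamber of finite volume has an automorphic correction. Kim and Lee \cite[\S 1.3]{KL-E} gave heuristic reasons for a general existence theorem. They asked how a correction can be constructed, whether it is unique, and when it is a superalgebra.

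Corrections have been found one family at a time, by means of Borcherds products and Jacobi lifts. Gritsenko and Nikulin treated many algebras of rank $3$ \cite{GN-II, GN-02} and most of those attached to $2$-reflective lattices \cite{GN-18}. Kim and Lee corrected the rank two algebras $\mathcal H(3)$, $\mathcal H(11)$, $\mathcal H(66)$ by Hilbert modular forms \cite{KL}; see \cite{KLZ} for more cases in rank two and \cite{KL-E} for $E_{10}$. Related results are in \cite{Ba, SWW}. These methods meet obstructions. For instance, Cho \cite{Cho} reports that the Borcherds product with the natural reflective divisor is obstructed for $4$ of the $44$ symmetrizable hyperbolic Cartan matrices of rank $3$.

In this paper we treat all ranks at once. Let $W^{\mathrm{ev}}$ be the even part of $W$. In section 5.1, we show that for $n\ge 3$ the algebra $\mathfrak g$ has an automorphic correction of integral weight {\em if and only if $W^{\mathrm{ev}}\rtimes\Sym$ is a congruence subgroup} (Theorem \ref{main}). Necessity comes from the congruence subgroup property of $\Spin(n,2)$. For sufficiency we write down a correction as a signed sum of theta series.

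In section 5.2, we verify the criterion for hyperbolic diagrams. Thus {\em every symmetrizable hyperbolic Kac-Moody algebra has a holomorphic automorphic correction} (Theorem \ref{thm-hyp}). This covers all such algebras of rank two and the $142$ of higher rank \cite{CCC}. The weight is $2^{n-2}$, and the correction can be chosen to have the same root multiplicities as $\mathfrak g$ up to any given height.

In section 5.3, we apply the criterion to the sixteen symmetric Cartan matrices of rank $3$ classified in \cite{GN-I}. Fifteen have a correction. The remaining one, whose chamber is a pentagon, has none of any weight, even if poles are allowed (Theorem \ref{thm-16}). Hence {\em the conjecture of Gritsenko and Nikulin is false}.

In section 6, we prove that when the chamber has finite volume, every holomorphic correction has infinitely many even and infinitely many odd imaginary simple roots (Theorem \ref{last}). It also follows that corrections are not unique, even in a fixed weight.

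The embedding of the tube domain into a Siegel space used here is due to Satake \cite{Sa}, and theta constants were pulled back along such embeddings by Freitag and Hermann \cite{FH}. The argument of section 6 adapts that of Knopp, Kohnen and Pribitkin \cite{KKP} to Koecher-Maass series. We do not claim that our corrections are Borcherds products or have reflective divisors. For corrections of half-integral weight we obtain, in general, only a necessary condition.

\vskip 1cm

\section{Lorentzian and Hyperbolic Kac-Moody Algebras} \label{algebras}

This section sets up the root data and proves a lemma on hyperbolic diagrams. Our general reference is \cite{Kac}.

\subsection{Lorentzian algebras}
Let $M$ be a lattice with an integral symmetric bilinear form of signature $(n-1,1)$, $n\ge 2$. Put $V=M\otimes\mathbb Q$ and $q(x)=-(x,x)$. Let $V^+$ be one of the two components of $\{x\in V_{\mathbb R}: q(x)>0\}$, and let $O^+(M)$ and $O^+(V)$ consist of the isometries preserving $V^+$. A {\em root} is a vector $\alpha\in M$ with $(\alpha,\alpha)>0$ such that $\alpha^\vee=2\alpha/(\alpha,\alpha)$ has integral products with $M$. We are given:
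\begin{enumerate}
\item a nontrivial group $W\subset O^+(M)$ generated by reflections $s_\alpha$ in roots;
\item a set $\Pi$ of roots, consisting of one outward normal for each wall of a fundamental chamber of $W$ in $V^+$;
\item a {\em lattice Weyl vector} $\rho\in V$, which satisfies $(\rho,\alpha^\vee)=-1$ for all $\alpha\in\Pi$.
\end{enumerate}
The Kac-Moody algebra $\mathfrak g$ with Cartan matrix $((\alpha^\vee,\alpha'))_{\alpha,\alpha'\in\Pi}$ is called {\em Lorentzian}. We set
\[ D=\{x\in V_{\mathbb R} : (x,\alpha)\le 0 \text{ for all }\alpha\in\Pi\},\qquad \mathcal M=D\cap \Vc . \]
If $x\in D$ and $w\in W$, then $wx-x$ is a nonnegative combination of elements of $\Pi$. If moreover $(x,\alpha)<0$ for all $\alpha\in\Pi$ and $w\ne 1$, then $wx\notin D$. Every vector of $V\cap\Vc$ is $W$-conjugate to a vector of $\mathcal M$.

Let $\Sym=\{\sigma\in O^+(M):\sigma\Pi=\Pi\}$, and define
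\[ G=W\rtimes\Sym,\qquad \varepsilon(w\sigma)=\det(w),\qquad G_0=\ker\varepsilon=W^{\mathrm{ev}}\rtimes\Sym . \]

\begin{Lem}[cf. \cite{N}] \label{lem-cone}
If $n\ge 3$ and $G$ has finite index in $O^+(M)$, then $D\subset\Vc$.
\end{Lem}

\begin{proof}
The group $G$ has finite covolume and permutes the mirrors of $W$. Hence the mirrors accumulate at every boundary point of hyperbolic space. Suppose that $x\in D$ and $x\notin\Vc$. The segment from $x$ to a generic point of $\mathcal M$ meets $\partial V^+$ in a nonzero interior point of $D$. But no mirror meets the interior of $D$.
\end{proof}

If $D\subset\Vc$, then $\Pi$ spans $V$ and $0\ne\rho\in\Vc$. In this case $\Sym$ is the stabilizer of $\rho$ in $G$, and $G$ preserves $\rho+M$. We call $\mathfrak g$ {\em elliptic} if the chamber has finite hyperbolic volume. Then $\Pi$ is finite, $D\subset\Vc$ and $q(\rho)>0$.

\subsection{Hyperbolic algebras}
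A connected Dynkin diagram of indefinite type is {\em hyperbolic} if all its proper connected subdiagrams are of finite or affine type. Suppose that it is symmetrizable, with simple roots $\alpha_1,\dots,\alpha_n$ and $a_{jk}=(\alpha_j^\vee,\alpha_k)$. Let $Q$, $Q^\vee$ and $P$ be the root, coroot and weight lattices. By \cite[\S 5.10]{Kac}, the algebra is Lorentzian and elliptic with $M=Q$, and its set of real roots is
\begin{equation} \label{eqn-real}
\Delta_{\mathrm{re}}=\{\alpha\in Q : (\alpha,\alpha)>0,\ \alpha^\vee\in Q^\vee\}.
\end{equation}

\begin{Lem} \label{lem-inv}
For a symmetrizable hyperbolic diagram, every $\tau\in\Sym$ of order $2$ acts nontrivially on $P/Q$.
\end{Lem}

\begin{proof}
Let $\omega_j$ be the fundamental weights. With $j,k$ running over representatives of the $\tau$-orbits of length $2$, we have
\[ \alpha_k-\alpha_{\tau k}=\sum_j B_{jk}(\omega_j-\omega_{\tau j}),\qquad B_{jk}=a_{jk}-a_{j,\tau k}. \]
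So $\tau$ acts trivially on $P/Q$ only if $\det B=\pm1$. Let $X$ be a connected component of the subdiagram of nodes moved by $\tau$. Choose a connected set $H\subset X$ representing each orbit in $X\cup\tau X$ once; if $\tau X=X$, lift a spanning tree of $X/\tau$. Then $B$ has the diagonal block $B_H=A_H+E$, where $A_H$ is the Cartan matrix of $H$ and $E_{jk}=-a_{j,\tau k}\ge0$. It suffices to show that $\det B_H\ge 2$.

This is clear if $|H|=1$, so let $|H|\ge2$ and $n\ge 2|H|\ge 4$. Every connected subdiagram with at most $n-2$ nodes is of finite type. Hence $H$ is of finite type, all bonds satisfy $a_{jk}a_{kj}\le 3$, and every cycle has at least $n-1$ nodes.

If $E=0$, then $\tau X\neq X$ and $\tau$ fixes some node, so $n\ge|H|+3$. Thus $H$ lies in a larger connected diagram of finite type. It is therefore not $G_2$, $F_4$ or $E_8$, and $\det A_H\ge2$. If $E$ is nonzero and diagonal, then $\det B_H=\sum_{J\subset H}\det A_{H\setminus J}\prod_{j\in J}E_{jj}\ge 2$.

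Finally let $E_{jk}\ne0$ with $j\ne k$. The path from $j$ to $k$ in $H$, say with $l$ nodes, forms together with its image a cycle of length $2l$. Since $2l\ge n-1$, this path is all of $H$. If $l=2$, then $a_{jk}$ and $a_{j,\tau k}$ are nonzero and $\alpha_k,\alpha_{\tau k}$ have equal length, so $a_{jk}=a_{j,\tau k}$. Likewise $a_{kj}=a_{k,\tau j}$, and $B_H$ is diagonal with entries $\ge2$.

If $l\ge3$, a chord would give a cycle with at most $l+1\le n-2$ nodes, so there is none. Suppose that the cycle has a multiple bond. As $\alpha_j$ and $\alpha_{\tau j}$ have equal length, each half of the cycle has at least two. Deleting a suitable node leaves a proper connected subdiagram with at least three multiple bonds, which is impossible. So $B_H$ is the Cartan matrix of type $A_l$ with $+1$ placed in the two far corners, and $\det B_H=4$.
\end{proof}

\vskip 1cm

\section{Modular Forms on $O(n,2)$ and Congruence Subgroups} \label{modular}

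\subsection{Congruence subgroups}
Let $C$ be the Clifford algebra of $V$, with $v^2=q(v)$ for $v\in V$. Let $X\mapsto X^*$ be the anti-involution fixing $V$, and let $C_M$ be the subring generated by $M$. The group $O(M)$ acts on $C_M$ by automorphisms. The group $\Spin(V)$ consists of the even elements $u$ with $uu^*=1$ and $uVu^*=V$. Put
\[ K(N)=\Spin(V)(\mathbb Q)\cap(1+NC_M), \]
and let $\Gamma(N)$ be its image in $O^+(M)$ under $v\mapsto uvu^*$. The group $\Gamma(N)$ has determinant $1$ and acts trivially on $M/NM$. It has finite index in $O^+(M)$, because an isogeny maps arithmetic groups onto arithmetic groups.

A subgroup of $O^+(V)$ is a {\em congruence subgroup} if it contains some $\Gamma(N)$. This notion does not change if we replace $M$ by another lattice in $V$ or rescale the form.

\subsection{Modular forms}
Let $\widetilde V=\mathbb Qe_1\oplus\mathbb Qe_2\oplus V$ with $q(ae_1+be_2+v)=q(v)-ab$. For $z$ in the tube domain $\Omega=V_{\mathbb R}+iV^+$, the vector $\hat z=q(z)e_1+e_2+z$ is isotropic. A subgroup $O^+(\widetilde V_{\mathbb R})$ of index two in the orthogonal group acts on $\Omega$ by $g\hat z=j(g,z)\,\widehat{gz}$. The subgroup $O^+(V)$ acts linearly, with $j=1$. A {\em modular form} of weight $k\in\frac12\mathbb Z$ is a meromorphic function $\Phi$ on $\Omega$ such that
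\[ \Phi(gz)=\chi(g)\,j(g,z)^k\,\Phi(z) \]
for all $g$ in some arithmetic subgroup of $O^+(\widetilde V)$, where $\chi$ is a multiplier system. It is equivalent to use subgroups of finite index in the orthogonal group of a lattice $\left(\begin{smallmatrix}0&-m\\-m&0\end{smallmatrix}\right)\oplus M$, as in \cite{GN-02, KL}.

\begin{Lem} \label{lem-csp}
Let $n\ge3$, and let $\Phi\neq0$ be a modular form of integral weight. Then there exists $N$ such that $\Phi(\gamma z)=\Phi(z)$ for all $\gamma\in\Gamma(N)$.
\end{Lem}

\begin{proof}
The multiplier system gives a character of an arithmetic subgroup of $\Spin(\widetilde V)$. The group $\Spin(\widetilde V)$ is simply connected, absolutely almost simple, isotropic over $\mathbb Q$, and of real rank $2$. By property (T), the character has finite order. Every subgroup of finite index in an arithmetic subgroup of $\Spin(\widetilde V)$ contains a principal congruence subgroup. Indeed, the congruence kernel is central by \cite{Ra1, Ra2}, and it is then trivial by \cite{PR}, since $\Spin(n,2)$ is not topologically simply connected. So the kernel of the character contains $K(N)\subset\Spin(V)$ for some $N$.
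\end{proof}

\vskip 1cm

\section{Automorphic Correction} \label{correction}

In this section we recall the definition from \cite{GN-02, KL-E} and derive a necessary condition.

Write $e(x)=e^{2\pi ix}$. A modular form $\Phi$ is an {\em automorphic correction} of $\mathfrak g$ if
\begin{equation} \label{eqn-corr}
\Phi(z)=\sum_{w\in W}\det(w)\Big(e(-(w\rho,z))-\sum_{0\ne a\in M\cap\mathcal M}m(a)\,e(-(w(\rho+a),z))\Big)
\end{equation}
with $m(a)\in\mathbb Z$. If $\Phi$ has poles, we only ask that the series converge absolutely to $\Phi$ when $\mathrm{Im}\,z$ lies in some translate of $V^+$. The papers \cite{GN-02, KL} require $\Phi$ to be holomorphic.

By \cite{GN-02}, the function $\Phi$ is the denominator function of a generalized Kac-Moody superalgebra $\mathcal G$ with real simple roots $\Pi$. A vector $a$ with $q(a)>0$ is an even simple root of multiplicity $m(a)$ if $m(a)>0$, and an odd simple root of multiplicity $-m(a)$ if $m(a)<0$. The remaining $m(a)$ determine the isotropic simple roots. We have
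\[ \Phi(z)=e(-(\rho,z))\prod_{\alpha>0}(1-e(-(\alpha,z)))^{\mathrm{mult}(\mathcal G,\alpha)}, \]
where $\mathrm{mult}(\mathcal G,\alpha)$ is the superdimension of the root space.

\begin{Lem} \label{lem-stab}
Let $\Phi$ be as in \eqref{eqn-corr}. If $\gamma\in O^+(M)$ and $\Phi(\gamma z)=\pm\Phi(z)$, then $\gamma\in G$ and the sign is $\varepsilon(\gamma)$.
\end{Lem}

\begin{proof}
Write $\Phi=\sum b(\lambda)e(-(\lambda,z))$. Any two translates of $V^+$ meet, so we may compare coefficients, and $b(\gamma\lambda)=\pm b(\lambda)$. Hence the function
\[ h(y)=\min\{-(\lambda,y): b(\lambda)\ne0\},\qquad y\in V^+, \]
is $\gamma$-invariant. For $y\in\mathcal M$ and $a\in\mathcal M\cup\{0\}$ we have $-(w(\rho+a),y)\ge-(\rho+a,y)\ge-(\rho,y)$. So $h(y)=-(w\rho,y)$ on $w\mathcal M$. The vectors $w\rho$ are distinct, and therefore the chambers are the maximal regions on which $h$ is linear.

It follows that $\gamma=w\sigma$ with $w\in W$ and $\sigma\mathcal M=\mathcal M$. Since $\sigma$ preserves $h$, it fixes $\rho$ and permutes the vectors $s_\alpha\rho=\rho+\alpha$, $\alpha\in\Pi$, which belong to the adjacent chambers. Thus $\sigma\in\Sym$. Finally, $b(\gamma\rho)=b(w\rho)=\det(w)\,b(\rho)$.
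\end{proof}

\begin{Prop} \label{prop-nec}
Let $n\ge3$, and suppose that $\mathfrak g$ has an automorphic correction $\Phi$. Then $G$ is a congruence subgroup. If the weight is integral, then $G_0$ is a congruence subgroup.
\end{Prop}

\begin{proof}
Apply Lemma \ref{lem-csp} to $\Phi^2$, respectively to $\Phi$, and use Lemma \ref{lem-stab}.
\end{proof}

\vskip 1cm

\section{Theta Series Attached to a Clifford Algebra} \label{theta}

Throughout this section we assume that $D\subset\Vc$. We construct modular forms with integral coefficients in which $e(-(\rho,z))$ occurs exactly once.

\subsection{Definition}
If $q(\rho)>0$, put $Y_0=1$ and $\xi=\rho$. If $q(\rho)=0$, which forces $n\ge3$, put $Y_0=\rho$ and choose $\xi\in V\cap V^+$ with $-2(\xi,\rho)=1$. In both cases $Y_0\xi Y_0^*=\rho$. Let
\[ I=CY_0,\qquad \Lambda=C_MY_0,\qquad d=\dim I . \]
Thus $d=2^n$ in the first case and $d=2^{n-1}$ in the second, and always $4\mid d$.

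Let $\tr:C\to\mathbb Q$ be the trace of left multiplication divided by $2^n$. The form $\beta(Y,Y')=\tr(Y^*Y'\xi)$ on $I$ is symmetric, and $\beta(vY,Y')=\beta(Y,vY')$ for $v\in V$. Define a quadratic map $\mu:I\to V$ by
\[ -(\mu(Y),z)=\beta(zY,Y)=\tr(zY\xi Y^*)\qquad\text{for all } z\in V . \]

\begin{Lem} \label{lem-mu}
\begin{enumerate}
\item For $y\in V^+$, the form $\beta(yY,Y)$ is positive definite. Hence $\beta$ is non-degenerate, $\mu(I)\subset\Vc$, and $\mu$ has finite fibers on $\Lambda$.
\item We have $\mu(Y_0)=\rho$, $\mu(uY)=u\mu(Y)u^*$ for $u\in\Spin(V)$, and $\mu(\sigma Y)=\sigma\mu(Y)$ for $\sigma\in\Sym$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Take an orthogonal basis $v_0,\dots,v_{n-1}$ of $V_{\mathbb R}$ with $v_0\in V^+$, $v_0^2=1$ and $v_i^2=-1$ for $i>0$. The map $X\mapsto v_0X^*v_0$ inverts each monomial in the $v_i$. So the monomials are orthonormal for the form $\tr(X^*v_0Xv_0)$. Up to positive scalars, $y=uv_0u^*$ and $\xi=u'v_0u'^*$ with $u,u'\in\Spin(V)(\mathbb R)$. The substitution $X=u^*Yu'$ proves the claim.

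(2) If $Y=XY_0$, then $Y\xi Y^*=X\rho X^*$. The assertions follow, since $\sigma$ fixes $\rho$ and $Y_0$.
\end{proof}

For $N\in\mathbb N$, we define the holomorphic function
\begin{equation} \label{eqn-theta}
f_N(z)=\sum_{Y\in Y_0+N\Lambda}e(-(\mu(Y),z)),\qquad z\in\Omega .
\end{equation}

\subsection{Modularity}

\begin{Prop} \label{prop-mod}
The function $f_N$ is a modular form of weight $d/4$, with trivial multiplier system on a suitable arithmetic group.
\end{Prop}

\begin{proof}
Let $x=ae_1+be_2+v\in\widetilde V$ act on pairs $\mathbf Y=(Y_1,Y_2)\in I\oplus I$ by
\[ x\mathbf Y=(vY_1-aY_2,\ bY_1-vY_2). \]
The square of this operator is $q(x)$, so we obtain a module over the Clifford algebra of $\widetilde V$. Consider the symplectic form $\omega(\mathbf Y,\mathbf Y')=\beta(Y_1,Y_2')-\beta(Y_2,Y_1')$. The expression
\[ \omega(x\mathbf Y,\mathbf Y')=\beta(vY_1,Y_2')+\beta(vY_2,Y_1')-a\beta(Y_2,Y_2')-b\beta(Y_1,Y_1') \]
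is symmetric, so $x$ is skew-adjoint. This gives a homomorphism $\Spin(\widetilde V)\to Sp(I\oplus I,\omega)$ defined over $\mathbb Q$.

For $z\in\Omega$, put $\iota_z(Y)=(zY,Y)$ and $\pi_z(\mathbf Y)=Y_1-zY_2$. Then $\hat z$ acts as $\iota_z\pi_z$, and $\omega(\iota_zY,\mathbf Y')=-\beta(Y,\pi_z\mathbf Y')$. Let $g\in\Spin(\widetilde V)(\mathbb R)$, and write $z'=gz$ and $j=j(g,z)$. The relation $g\,\iota_z\pi_z=j\,\iota_{z'}\pi_{z'}g$ shows that $g\iota_z=\iota_{z'}J$ for a linear map $J$ of $I_{\mathbb C}$, and that $J\pi_z=j\pi_{z'}g$. Hence
\[ \beta(JY,J\pi_z\mathbf Y')=-j\,\omega(g\iota_zY,g\mathbf Y')=j\,\beta(Y,\pi_z\mathbf Y'). \]
As $\pi_z$ is onto, we get $(\det J)^2=j^d$.

Choose a basis of $N\Lambda$ in the second summand, and its $\beta$-dual basis in the first. The image of $\iota_z$ is then the graph of the symmetric matrix $Z(z)$ of the form $\beta(zY,Y')$, which lies in the Siegel upper half-space by Lemma \ref{lem-mu}. If $g$ has the matrix $\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{smallmatrix}\right)$, then $Z(gz)=(\mathsf AZ+\mathsf B)(\mathsf CZ+\mathsf D)^{-1}$ and $J=\mathsf CZ+\mathsf D$. Moreover,
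\[ f_N(z)=\vartheta(Z(z)),\qquad \vartheta(Z)=\sum_{x\in x_0+\mathbb Z^d}e(x^tZx), \]
with $x_0\in\mathbb Q^d$. The function $\vartheta^4$ is a Siegel modular form of weight $2$ for a congruence subgroup of $Sp_{2d}(\mathbb Z)$ \cite[Ch.~II, \S5]{Mu}. So $f_N(gz)^4=j(g,z)^df_N(z)^4$ for $g$ in an arithmetic subgroup of $\Spin(\widetilde V)$. Thus $f_N$ has weight $d/4$ and a character of order dividing $4$. We pass to the kernel of this character.
\end{proof}

\subsection{Separation of orbits}

\begin{Lem} \label{lem-sep}
Let $K=K(N_0)$, and let $Y\in\Lambda$ with $Y\notin KY_0$. Then $KY\cap(Y_0+N\Lambda)=\emptyset$ for some $N$.
\end{Lem}

\begin{proof}
Let $\widehat K$ be the group of $u\in\Spin(V)(\mathbb A_f)$ with $u\in1+N_0(C_M\otimes\widehat{\mathbb Z})$. It is compact and open, and its rational points form $K$. If the assertion fails, compactness gives $\hat u\in\widehat K$ with $Y=\hat uY_0$. When $Y_0=1$, the element $\hat u=Y$ is rational, so $Y\in K$, a contradiction.

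Now let $Y_0=\rho$. Choose a hyperbolic plane in $V$ containing $\rho$, with orthogonal complement $V_0$. The stabilizer of the vector $\rho$ in $\Spin(V)$ is $\Spin(V_0)\ltimes U$, where $U=\{1+v\rho: v\in V_0\}$ is a vector group. If $u\rho=\rho$ in $C$, then $u\rho u^*=\rho u^*=\rho$, so $u$ lies in this stabilizer. We have $U\rho=\{\rho\}$, and right multiplication by $\rho$ is injective on the Clifford algebra of $V_0$. Therefore $\{u\in\Spin(V):u\rho=\rho\}=U$.

The variety $\{u\in\Spin(V):u\rho=Y\}$ is nonempty, so it is a $U$-torsor over $\mathbb Q$. Hence it has a rational point $u_0$, and $\hat u\in u_0U(\mathbb A_f)$. Since $U(\mathbb Q)$ is dense in $U(\mathbb A_f)$, the coset $u_0U(\mathbb Q)$ meets $\widehat K$. Thus $Y\in K\rho$, a contradiction.
\end{proof}

\vskip 1cm

\section{Existence of Automorphic Corrections} \label{existence}

In this section we prove the criterion and apply it to hyperbolic algebras and to the symmetric algebras of rank $3$.

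\subsection{The criterion}

\begin{Prop} \label{prop-suf}
Let $n\ge2$. Assume that $D\subset\Vc$ and that $G_0$ is a congruence subgroup. Let $F$ be a finite set of nonzero vectors in $M\cap\mathcal M$. Then $\mathfrak g$ has a holomorphic automorphic correction of weight $d/4$ with $m(a)=0$ for all $a\in F$.
\end{Prop}

\begin{proof}
Choose $N_0$ with $\Gamma(N_0)\subset G_0$, and let $K=K(N_0)$. Put $\Sigma=G\rho\cup G(\rho+F)$. This is a finite union of $\Gamma(N_0)$-orbits. By Lemma \ref{lem-mu}, the set $\Lambda\cap\mu^{-1}(\Sigma)$ is a finite union of $K$-orbits. If $N$ is sufficiently divisible, the coset $\mathcal Y=Y_0+N\Lambda$ has the following properties:
\begin{enumerate}
\item $\mu(\mathcal Y)\subset\rho+M$;
\item $\mathcal Y\cap\mu^{-1}(\rho)=\{Y_0\}$;
\item $\mathcal Y\cap\mu^{-1}(\Sigma)\subset KY_0$.
\end{enumerate}
Indeed, (1) holds because $\mu$ is a rational quadratic map, (2) because its fibers are finite, and (3) by Lemma \ref{lem-sep}.

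The group $K$ acts on the finite set $\Lambda/N\Lambda$. Let $K'$ be the stabilizer of $\mathcal Y$, and let $\Gamma'$ be its image in $O^+(M)$. The group $\Sym$ preserves $\mathcal Y$ and normalizes $K'$. So $H=\Gamma'\cdot\Sym$ is a subgroup of finite index in $G$, and $H\subset G_0$.

Write $f_N=\sum c(\lambda)e(-(\lambda,z))$. The integers $c(\lambda)$ are $H$-invariant by Lemma \ref{lem-mu}. Since $\mathcal Y\cap KY_0=K'Y_0$, the properties (2) and (3) give
\begin{equation} \label{eqn-c}
c(\lambda)=1\ \text{ for }\lambda\in H\rho,\qquad c(\lambda)=0\ \text{ for }\lambda\in\Sigma\setminus H\rho .
\end{equation}
Now define
\begin{equation} \label{eqn-Phi}
\Phi(z)=\sum_{g\in G/H}\varepsilon(g)\,f_N(g^{-1}z)=\sum_\lambda b(\lambda)\,e(-(\lambda,z)).
\end{equation}
By Proposition \ref{prop-mod}, each of the finitely many summands is a holomorphic modular form of weight $d/4$ with trivial multiplier system on some arithmetic group. Hence so is $\Phi$.

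The coefficients $b(\lambda)=\sum_g\varepsilon(g)c(g^{-1}\lambda)$ are integers supported on $(\rho+M)\cap\Vc$, and $b(w\lambda)=\det(w)b(\lambda)$ for $w\in W$. The stabilizer of $\rho$ in $G$ lies in $H$, so $g^{-1}\rho\in H\rho$ only if $g\in H$. Also $\rho+a\notin G\rho=W\rho$ for $a\in F$. From \eqref{eqn-c} we obtain $b(\rho)=1$ and $b(\rho+a)=0$ for $a\in F$.

Every vector in the support is $W$-conjugate to some $\lambda\in\mathcal M$. As $b(\lambda)\ne0$, no $s_\alpha$ fixes $\lambda$. So for each $\alpha\in\Pi$ the integer $(\lambda,\alpha^\vee)$ is at most $-1$. This means that $\lambda-\rho\in M\cap D=M\cap\mathcal M$. Therefore $\Phi$ has the form \eqref{eqn-corr} with $m(a)=-b(\rho+a)$.
\end{proof}

We can now prove our main result.

\begin{Thm} \label{main}
Let $\mathfrak g$ be a Lorentzian Kac-Moody algebra on a lattice of rank $n\ge3$. The following are equivalent.
\begin{enumerate}
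\item $\mathfrak g$ has an automorphic correction of integral weight, possibly with poles.
\item $\mathfrak g$ has a holomorphic automorphic correction, of weight $2^{n-2}$ if $(\rho,\rho)\neq0$ and of weight $2^{n-3}$ if $(\rho,\rho)=0$.
\item $W^{\mathrm{ev}}\rtimes\Sym$ is a congruence subgroup.
\end{enumerate}
In {\rm (2)}, any given finite set of the numbers $m(a)$ can be taken to be zero.
\end{Thm}

\begin{proof}
Proposition \ref{prop-nec} shows that (1) implies (3). Lemma \ref{lem-cone} and Proposition \ref{prop-suf} show that (3) implies (2) and the last assertion. Clearly (2) implies (1).
\end{proof}

\begin{Rmk}
If $\Sym\subset SO(V)$, then $G_0=G\cap SO(V)$. In this case Proposition \ref{prop-nec} shows that the words ``of integral weight'' can be omitted from (1).
\end{Rmk}

\subsection{Hyperbolic algebras}

\begin{Thm} \label{thm-hyp}
Let $\mathfrak g$ be a symmetrizable hyperbolic Kac-Moody algebra of rank $n\ge2$. Then $G_0$ is a congruence subgroup. For every $T>0$, the algebra $\mathfrak g$ has a holomorphic automorphic correction $\mathcal G$ of weight $2^{n-2}$, graded by the root lattice of $\mathfrak g$, such that
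\[ \mathrm{mult}(\mathcal G,\alpha)=\mathrm{mult}(\mathfrak g,\alpha)\qquad\text{for all positive $\alpha$ of height at most } T. \]
\end{Thm}

\begin{proof}
Take $M=Q$. If $N$ is sufficiently divisible, then every $\gamma\in\Gamma(N)$ preserves $Q^\vee$ and $P$, and acts trivially on $P/Q$. By \eqref{eqn-real}, $\gamma$ preserves the set of real roots, so $\gamma=w\sigma\in G$. The group $W$ acts trivially on $P/Q$, and hence so does $\sigma$. By Lemma \ref{lem-inv}, the order of $\sigma$ is odd. Thus $\det(\sigma)=1$ and $\varepsilon(\gamma)=\det(\gamma)=1$. This proves that $\Gamma(N)\subset G_0$.

Apply Proposition \ref{prop-suf}, where $F$ is the set of nonzero $a\in Q\cap\mathcal M$ of height at most $T$. The height of $w(\rho+a)-\rho$ is at least that of $a$. So \eqref{eqn-corr} agrees with the denominator function of $\mathfrak g$ in all terms $e(-(\rho+\alpha,z))$ with $\alpha$ of height at most $T$. The two products therefore have the same exponents in this range.
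\end{proof}

\subsection{Symmetric algebras of rank $3$}
Gritsenko and Nikulin \cite{GN-I} proved that there are exactly $16$ symmetric generalized Cartan matrices of rank $3$ and elliptic type with a lattice Weyl vector. They are the entries of \cite[Table 1]{GN-I} whose twisting coefficients all equal $1$. The entry with $(\rho,\rho)=-7/18$ is
\begin{equation} \label{eqn-pent}
\begin{pmatrix} 2&0&-6&-7&-2\\ 0&2&-2&-6&-6\\ -6&-2&2&0&-6\\ -7&-6&0&2&-2\\ -2&-6&-6&-2&2\end{pmatrix}.
\end{equation}

We use the space of rational binary forms $[a,b,c]=aX^2+2bXY+cY^2$, with norm $2(b^2-ac)$. The associated hyperbolic plane is the upper half-plane, and the mirror of $[a,b,c]$ is $a|\tau|^2+2b\,\mathrm{Re}\,\tau+c=0$. The spin group is $SL_2$, and congruence subgroups have their classical meaning.

\begin{Lem} \label{lem-tri}
Let $\mathcal T\subset O^+(V)$ be a triangle reflection group of one of the types
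\[ (2,4,6),\quad (2,6,6),\quad (2,4,\infty),\quad (2,6,\infty),\quad (4,4,\infty),\quad (6,6,\infty). \]
Then the kernel of every character $\mathcal T\to\{\pm1\}$ is a congruence subgroup.
\end{Lem}

\begin{proof}
The representation $V$ is absolutely irreducible. So its rational form is unique, the quadratic form is unique up to a scalar, and we may use any rational model.

The first two groups are the Weyl groups of the linear hyperbolic diagrams with simple roots of norms $(2,4,12)$ and $(2,6,18)$. These diagrams have no symmetries, so $\mathcal T$ is a congruence subgroup by Theorem \ref{thm-hyp}. Suppose that the simple reflections occur $n_1,n_2,n_3$ times in a word for $\gamma\in\Gamma(N)\subset\mathcal T$. We must show that each $n_i$ is even when $3\mid N$. In the first case, $\gamma$ has trivial determinant and spinor norm. So $n_1+n_2+n_3$ is even and $2^{n_1}4^{n_2}12^{n_3}$ is a square, as required. In the second case, the simple reflections are lower triangular on $Q/3Q$, and the diagonal entries of $\gamma$ are $(-1)^{n_i}$.

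For $p=2,3$, the reflections $r_0\tau=-\bar\tau$, $r_1\tau=1-\bar\tau$ and $r_2\tau=1/(p\bar\tau)$ generate a group $\mathcal T\supset\Gamma_0(p)$ of type $(2,2p,\infty)$. Its subgroup $\mathcal T'=\langle r_0r_1r_0,r_1,r_2\rangle$ has index $2$ and type $(2p,2p,\infty)$. Put $r=6/(p-1)$ and $u(\tau)=p^{-r/4}(\eta(\tau)/\eta(p\tau))^r$. The transformation laws of the Dedekind function $\eta$ give
\[ u\circ r_0=\bar u,\qquad u\circ r_1=-i\bar u,\qquad u\circ r_2=1/\bar u . \]
This defines a homomorphism $\pi$ from $\mathcal T$ onto the product of a dihedral group of order $8$ and $\mathbb Z/2$. The abelianization of this product is $(\mathbb Z/2)^3$, and $\pi(\mathcal T')\cong(\mathbb Z/2)^3$. Hence $\ker\pi\subset\mathcal T'$, and every sign character of $\mathcal T$ or $\mathcal T'$ is trivial on $\ker\pi$. Since the eta quotient $u$ is invariant under a congruence subgroup, $\ker\pi$ is a congruence subgroup.
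\end{proof}

\begin{Thm} \label{thm-16}
The Kac-Moody algebra with Cartan matrix \eqref{eqn-pent} has no automorphic correction, for any lattice $M$ and any weight in $\frac12\mathbb Z$, with or without poles. The other fifteen algebras have holomorphic automorphic corrections.
\end{Thm}

\begin{proof}
Suppose that \eqref{eqn-pent} has a correction $\Phi$. By Proposition \ref{prop-nec} and Lemma \ref{lem-cone}, the set $\Pi$ spans $V$. After rescaling, we may therefore take the binary forms
\[ \Pi=\{[1,0,-1],\ [0,1,0],\ [0,-1,6],\ [1,-3,8],\ [2,-3,4]\}, \]
whose Gram matrix is \eqref{eqn-pent}. The Weyl vector is $\rho=[\frac13,-\frac12,\frac43]$, and the chamber is the pentagon
\[ 0\le\mathrm{Re}\,\tau\le3,\qquad |\tau|\ge1,\qquad |\tau-3|\ge1,\qquad |\tau-\tfrac32|\ge\tfrac12 . \]

Here $\Omega$ is the Siegel upper half-space of genus $2$. The series $\theta(Z)=\sum_{x\in\mathbb Z^2}e(x^tZx)$ has weight $\frac12$ and is invariant under the linear action of $SL_2(\mathbb Z)$. One of $\Phi$ and $\Phi\theta$ has integral weight. By Lemma \ref{lem-csp}, $\Phi$ is invariant under some $\Gamma(N)$, and $\Gamma(N)\subset G_0$ by Lemma \ref{lem-stab}. The only nontrivial symmetry of the pentagon is $\tau\mapsto3-\bar\tau$, which has determinant $-1$. So $G_0\cap SO(V)=W^{\mathrm{ev}}$, and $W^{\mathrm{ev}}\subset PSL_2(\mathbb Z)$ is a congruence subgroup.

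The cusps of $W^{\mathrm{ev}}$ are the ideal vertices $\infty$, $1$, $2$. The stabilizer of each is generated by the product of the reflections in the two adjacent walls. These generators are
\[ \begin{pmatrix}1&6\\0&1\end{pmatrix},\qquad P_1=\begin{pmatrix}4&-3\\3&-2\end{pmatrix},\qquad P_2=\begin{pmatrix}7&-12\\3&-5\end{pmatrix}, \]
so the cusp widths are $6,3,3$. By Wohlfahrt's theorem \cite{Wo}, a congruence subgroup whose cusp widths divide $6$ contains the principal congruence subgroup of level $6$. But
\[ P_1P_2P_1^{-1}\equiv\begin{pmatrix}1&3\\0&1\end{pmatrix}\pmod 6 . \]
Hence $\tau\mapsto\tau+3$ lies in $W^{\mathrm{ev}}$, although the width at $\infty$ is $6$. This is a contradiction.

Five of the other fifteen chambers are triangles, and Theorem \ref{thm-hyp} applies to them. Each of the remaining ten is circumscribed about a circle centered at $\rho$, and its angles are equal or alternate between two values. It therefore has a dihedral group of symmetries. Together with $W$, this group generates a triangle group $\mathcal T\subset G$:
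\[
\begin{array}{c|c|c||c|c|c}
\text{sides}&\text{angles}&\mathcal T&\text{sides}&\text{angles}&\mathcal T\\ \hline
4&\pi/2,\ \pi/3&(2,4,6)&4&0&(2,4,\infty)\\
4&\pi/3&(2,4,6)&4&0,\ \pi/3&(2,6,\infty)\\
6&\pi/2&(2,4,6)&6&0&(2,6,\infty)\\
6&\pi/3&(2,6,6)&8&0,\ \pi/2&(4,4,\infty)\\
4&0,\ \pi/2&(2,4,\infty)&12&0,\ \pi/3&(6,6,\infty)
\end{array}
\]
By Lemma \ref{lem-tri}, the group $G_0\cap\mathcal T$ is a congruence subgroup, and Theorem \ref{main} applies.
\end{proof}

\begin{Rmk}
For nine of the eleven non-compact chambers other than the pentagon, corrections with reflective divisors were found by Gritsenko and Nikulin; see \cite{GN-97, GN-II}.
\end{Rmk}

\vskip 1cm

\section{Signs of the Simple Root Multiplicities}

In this section we show that odd simple roots cannot be avoided.

\begin{Thm} \label{last}
Let $\mathfrak g$ be elliptic, $n\ge2$, and let $\Phi$ be a holomorphic automorphic correction of $\mathfrak g$, of any weight $k$. Among the $a\in M\cap\mathcal M$ with $q(a)>0$, infinitely many have $m(a)>0$ and infinitely many have $m(a)<0$.
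\end{Thm}

\begin{proof}
Put $|\lambda|=q(\lambda)^{1/2}$, $\mathbb H=\{y\in V^+:|y|=1\}$ and $\mathcal P=\mathbb H\cap\mathcal M$. Consider functions on $\mathbb H$ with $\varphi(wy)=\det(w)\varphi(y)$ for $w\in W$. Each cusp of $\mathcal P$ is fixed by a reflection in $W$, so these functions are cuspidal, and the Laplacian has discrete spectrum on them. Let $\varphi$ be the lowest eigenfunction, and write its eigenvalue as $\delta^2-\nu^2$ with $\delta=(n-2)/2$. It is the Dirichlet ground state of $\mathcal P$, so we may assume that $\varphi>0$ inside $\mathcal P$. It is bounded, and in each cusp it decays faster than any power of the height.

The map $z\mapsto-z/q(z)$ comes from an element of $O^+(\widetilde V)$ which commutes with $W$. Hence
\[ \Phi^\sharp(z)=q(z/i)^{-k}\,\Phi(-z/q(z)) \]
is a holomorphic modular form with $\Phi^\sharp(wz)=\det(w)\Phi^\sharp(z)$. Its multiplier system has finite order. (For $n=2$, the space $V$ is anisotropic and $\Phi^\sharp$ is a Hilbert modular form.) By the Koecher principle, its Fourier coefficients $b^\sharp(\lambda)$ are supported on a lattice intersected with $\Vc$, and they grow polynomially in a Euclidean norm $\|\lambda\|$. They vanish on the mirrors. The same holds for the coefficients $b(\lambda)$ of $\Phi$.

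If a lattice vector $\lambda$ lies in the interior $D^\circ$ of $D$, then $\lambda-c\rho\in D$ for a fixed $c>0$. So $q(\lambda)\ge-c(\lambda,\rho)\gg\|\lambda\|$. It follows that
\[ L(s)=\sum_{\lambda\in D^\circ}b(\lambda)\,\varphi(\lambda/|\lambda|)\,|\lambda|^{-s} \]
and the corresponding series $L^\sharp(s)$ converge absolutely for large $\mathrm{Re}\,s$. The term $\lambda=\rho$ is nonzero, and it is the only one with the smallest $|\lambda|$. So $L\neq0$.

Unfolding and the mean value property of eigenfunctions give, for $t>0$,
\begin{align*}
R(t):=\int_{\mathcal P}\Phi(ity)\varphi(y)\,dy&=\sum_{\lambda\in D^\circ}b(\lambda)\int_{\mathbb H}e^{2\pi t(\lambda,y)}\varphi(y)\,dy\\
&=c'\sum_{\lambda\in D^\circ}b(\lambda)\,\varphi(\lambda/|\lambda|)\,(t|\lambda|)^{-\delta}K_\nu(2\pi t|\lambda|),
\end{align*}
where $c'>0$ and $K_\nu$ is the Bessel function. Define $R^\sharp$ in the same way. Both functions decay exponentially as $t\to\infty$, and $R(t)=t^{-2k}R^\sharp(1/t)$. Taking Mellin transforms, we see that $L$ is entire and that
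\begin{equation} \label{eqn-fe}
\gamma(s)L(s)=\gamma(2k-s)L^\sharp(2k-s),\qquad \gamma(s)=\pi^{-s}\,\Gamma(\tfrac{s-\delta+\nu}2)\,\Gamma(\tfrac{s-\delta-\nu}2).
\end{equation}
In particular $L^\sharp\ne0$. For a large fixed $x>k$, the first nonzero term of $L^\sharp$ dominates, and $|L^\sharp(x+it)|$ is bounded below. By \eqref{eqn-fe} and Stirling's formula, $|L(2k-x-it)|\gg|t|^{2x-2k}$ as $|t|\to\infty$. So the series $L$ does not converge absolutely in the whole plane.

The isotropic vectors $a\in\mathcal M$ lie on the finitely many rays over the cusps of $\mathcal P$. For such $a$ and $\lambda=\rho+a$, the height of $\lambda/|\lambda|$ in the cusp is proportional to $|\lambda|$. Thus these terms of $L$ converge absolutely for all $s$. Suppose that all but finitely many of the remaining $m(a)$ were $\ge0$, or all but finitely many were $\le 0$. Since $L$ is entire, Landau's theorem would show that $L$ converges absolutely for all $s$. This is a contradiction.
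\end{proof}

\begin{Cor}
The denominator function of an elliptic algebra is never a modular form. If an elliptic algebra has $G_0$ a congruence subgroup, then it has infinitely many holomorphic automorphic corrections of weight $2^{n-2}$.
\end{Cor}

\begin{proof}
The denominator function is holomorphic on $\Omega$ and has all $m(a)=0$, so the first assertion follows from Theorem \ref{last}. Given finitely many holomorphic corrections, choose for each a vector $a$ with $m(a)\ne0$. Proposition \ref{prop-suf} gives a correction for which all these $m(a)$ vanish.
\end{proof}

\begin{Rmk}
Theorem \ref{last} applies to the correction of $E_{10}$ in \cite{KL-E}, although all exponents in its product expansion are positive. These exponents are superdimensions, so their positivity does not exclude odd simple roots.
\end{Rmk}

\end{document}
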